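\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[centering,text={15cm,23cm}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\X}{\mathfrak X}
\newcommand{\bX}{\bar{\mathfrak X}}
\newcommand{\Y}{\mathfrak Y}
\newcommand{\D}{\mathfrak D}
\newcommand{\C}{\mathbf C}
\newcommand{\m}{\mathfrak m}
\newcommand{\BP}{(\bar B,\bar{\mathscr P})}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}

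\begin{document}
\title[Intrinsic and toric degeneration mirrors]{Intrinsic mirrors and toric degeneration mirrors agree in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the two mirror constructions of Gross and Siebert for a projective toric degeneration of arbitrary dimension. The intrinsic mirror of a resolution, restricted along the polarization, is always a toric degeneration with the expected intersection complex. If the dual intersection complex is simple, this family is the mirror given by the reconstruction algorithm, and the canonical and algorithmic scattering diagrams coincide. The same holds in the locally rigid case, for a unique choice of the free slab coefficients in $\kk\ps t$. The comparison was conjectured by Goncharov, who treated elliptic curves and K3 surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

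The Gross--Siebert program has an algorithmic mirror construction and an enumerative one. Our aim is to show that the second recovers the first.

\medskip\noindent\textbf{Toric degeneration mirrors.}
Let $\bX\to\mathcal S$ be a toric degeneration of $n$-dimensional Calabi--Yau varieties, with polarization $A$ and dual intersection complex $\BP$. When $\BP$ is locally rigid, the algorithm of \cite{GS1} turns a choice of initial slab functions into a scattering diagram, and hence into a family over $\kk\ps t$. The initial slab functions have some free coefficients $a=(a_{\rho,m})$. We write $\bar\D(a)$ for the diagram and $\check{\bX}(a)$ for the family. If $\BP$ is simple, there are no free coefficients.

\medskip\noindent\textbf{Intrinsic mirrors.}
For a log smooth resolution $\pi:\X\to\bX$, the intrinsic mirror of \cite{GS3,GS4} is defined by punctured Gromov--Witten invariants $N^\beta_{pqr}$. Here $p,q,r$ are integral points of the cone $\C\bar B$ and $\beta$ is a curve class. Its basechange by $\beta\mapsto\pi^*A\cdot\beta$ is $\check\X_A:=\Proj R$, where
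\begin{equation}\label{ring}
R=\bigoplus_p\kk\ps t\,\vartheta_p,\qquad
\vartheta_p\vartheta_q=\sum_r\alpha_{pqr}\vartheta_r,\qquad
\alpha_{pqr}=\sum_\beta N^\beta_{pqr}\,t^{\pi^*A\cdot\beta}.
\end{equation}

\medskip\noindent\textbf{Main conjecture.}
Goncharov \cite[Conjecture 1.7]{Go} makes two predictions for \emph{special} toric degenerations, which are locally rigid and have a smooth generic fibre and prescribed local models. First, after a finite basechange there is an \emph{admissible} resolution, which is in particular minimal log Calabi--Yau. Second, for every such resolution $\check\X_A$ is a toric degeneration mirror. His main theorem is the case of K3 surfaces. For $n\ge3$ he reduces the simple case, under further assumptions, to conjectures on punctured invariants and on subdivisions \cite[Section 6]{Go}. The introduction of \cite{GS3} also lists the comparison as known only for $n\le2$.

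\medskip\noindent\textbf{Strategy and results.}
We allow resolutions that are not minimal (Definition \ref{res}), as \cite{GS3,GS4} do. These exist without a basechange.

\begin{thmA}
Every projective toric degeneration $\bX\to\mathcal S$ has a resolution. For every resolution, $\check\X_A$ is well defined and comes from the basechange $\D_A$ of the canonical scattering diagram. Moreover:
\begin{enumerate}
\item If $\BP$ is simple, then $\D_A$ is the algorithmic scattering diagram. Hence $\check\X_A$ is isomorphic to the toric degeneration mirror, compatibly with theta functions.
\item If $\BP$ is locally rigid, then $\D_A=\bar\D(a)$ for a unique choice of $a_{\rho,m}\in\kk\ps t$. Hence $\check\X_A\cong\check{\bX}(a)$.
\end{enumerate}
\end{thmA}

Nothing is assumed about the dimension, the local models or the singularities of the generic fibre. When the algorithm does not apply, we still obtain a mirror of the expected kind.

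\begin{thmB}
For every projective toric degeneration and every resolution, $\check\X_A\to\Spec\kk\ps t$ is a toric degeneration. Its intersection complex is $\BP$, with the piecewise affine function defined by $A$.
\end{thmB}

In particular, the mirror central fibre always has a toric log Calabi--Yau structure. This is recorded as unknown in \cite[Section 3.2.4]{Go}.

\begin{corC}
The second prediction of \cite[Conjecture 1.7]{Go} holds for all special toric degenerations and all admissible resolutions, with the free slab coefficients (if any) taken in $\kk\ps t$. The whole conjecture holds for the degenerations of threefolds in \cite[Theorem C]{Go}.
\end{corC}

We do not prove the first prediction. Section \ref{disc} comments on this and on the power series in Theorem A(2).

The proof evaluates no punctured invariant. We deduce finiteness of $\D_A$ from the multiplication rule in $R$. For one well-chosen resolution, nef divisors control $\D_A$ near the vertices of $\bar{\mathscr P}$. A product with the Tate curve transfers this to all resolutions. Finally, we show that this control, together with the free coefficients, determines a consistent diagram.

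\medskip\noindent\textbf{Structure of the paper.}
Section \ref{setup} fixes the setup and Section \ref{resolutions} constructs resolutions. Section \ref{interp} constructs $\D_A$, and Section \ref{relating} proves the theorems.

\medskip\noindent\textbf{Related work.}
Comparing the two diagrams through a uniqueness statement was proposed in \cite[Remark 2.15]{GS5} and is the method of \cite{Go}. Arg\"uz and Gross \cite{AG} proved an analogous comparison for certain blowups of toric varieties. They too interpolate using a diagram in one dimension higher, and Lemma \ref{vertex}(2) adapts their proof of \cite[Theorem 2.41]{AG}. Bounding curve classes by an ample boundary divisor follows \cite{GS3} and \cite[Section 3.4]{Go}.

\medskip\noindent\textbf{Conventions.}
The field $\kk$ is algebraically closed of characteristic $0$, and $\mathcal S=\Spec\kk\ps\varpi$. Toric degenerations are as in \cite[Definition 1.2 and Assumption 1.3]{Go}. Thus they are projective, the components of $\bX_0$ are normal with connected intersections, and $\bX\to\mathcal S$ is toroidal outside a closed set $Z$ containing no toric stratum. We take $n\ge2$. We write $[F]_k$ for the coefficient of $t^k$ in $F$.

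\section{Setup and preliminaries}\label{setup}

\subsection{Scattering diagrams}

The space $\bar B$ is a compact connected $n$-manifold \cite[Proposition 4.10]{GS2}. The letters $\sigma,\rho,v$ denote cells of dimension $n,n-1,0$. A cell $\tau$ has a stratum $\bar X_\tau$ and a cone $\C\tau$ with lattice $M_\tau$. We put $\Lambda_\tau=\ker(\deg:M_\tau\to\mathbb Z)$.

The fan $\Sigma_v$ of $\bar X_v$ identifies every $M_\sigma$ with $v\in\sigma$ with one lattice $\mathbb Zv\oplus\Lambda_v$. We call this the \emph{chart at $v$}, and write $\tau_v\in\Sigma_v$ for the cone of a cell $\tau\ni v$. The polarization gives a strictly convex function $\varphi_v=\max_{\sigma\ni v}\varphi_\sigma$ on $\Sigma_v$, with linear pieces $\varphi_\sigma$ and kinks $\kappa_\rho=A\cdot\bar X_\rho>0$.

For $\rho=\sigma\cap\sigma'$, let $\ell_\rho\in M_\sigma^*$ be the primitive inward normal. We identify $M_\sigma$ with $M_{\sigma'}$ using the chart at one fixed vertex of $\rho$. The chart at any vertex $v\in\rho$ differs from it by $m\mapsto m+\ell_\rho(m)m_v$, for some $m_v\in\Lambda_\rho$. The convex hull $\Delta_\rho$ of the $m_v$ is the monodromy polytope.

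We use the wall structures of \cite{GHS}, lifted to $\C\bar B$ as in \cite[Section 4.2]{GHS}. We absorb the monodromy into the slab functions, so that no discriminant locus appears. A point of a rational cone is \emph{general} if it lies on no rational hyperplane in the span of the cone. A \emph{wall point} is a general point $y$ of an $n$-dimensional cone $H\cap\C\sigma$, with $H$ a rational hyperplane. It is a \emph{slab point} if it lies in some $\C\rho$, and \emph{interior} otherwise.

\begin{defn}\label{diagram}
A \emph{diagram} assigns a function $f_y$ to each wall point, as follows.
\begin{enumerate}
\item At an interior point, $f_y\in1+t\kk[\Lambda_\sigma\cap H]\ps t$, and $\log f_y$ contains no pure power of $t$. We put $g_y=f_y$.
\item At a slab point, $f_y\in\kk[\Lambda_\rho]\ps t$ is nonzero modulo $t$. We put $g_y=t^{\kappa_\rho}f_y$.
\item Modulo each power of $t$, the $f_y$ are constant on each of finitely many rational polyhedral cones and equal to $1$ elsewhere.
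\end{enumerate}
\end{defn}

A \emph{broken line} for $p\in\C\bar B(\mathbb Z)$ comes from infinity carrying $z^p$, and moves in direction $-m$ while it carries $cz^m$. At a wall point $y$, let $\ell$ be the primitive normal that is positive on the side it comes from. The monomial is then replaced by a term of $cz^mg_y^{\ell(m)}$. For general $x\in\C\sigma$, the sum of the final monomials of the broken lines ending at $x$ is $\vartheta_p(x)\in\kk[M_\sigma]\ps t$. Bends and slab crossings raise the order in $t$, so
\begin{equation}\label{modt}
[\vartheta_p(x)]_0=z^p\ \text{ if }p\in\C\sigma,\qquad [\vartheta_p(x)]_0=0\ \text{ otherwise}.
\end{equation}

Given a wall point $y$ and either of its primitive normals $\ell$, let $\vartheta_p(y^\pm)$ be the limits from the sides $\pm\ell>0$. A subscript $i$ selects the terms $z^m$ with $\ell(m)=i$. We call the diagram \emph{consistent} if
\begin{equation}\label{cross}
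\vartheta_p(y^-)_i=g_y^{\,i}\,\vartheta_p(y^+)_i\qquad(i\ge0),
\end{equation}
and if there are \emph{structure constants} $\alpha_{pqr}\in\kk\ps t$, independent of $x$, with
\begin{equation}\label{mult}
\vartheta_p(x)\vartheta_q(x)=\sum_{\deg r=\deg p+\deg q}\alpha_{pqr}\vartheta_r(x).
\end{equation}
A consistent wall structure in the sense of \cite{GHS} has these properties, and its family is $\Proj$ of the resulting ring \cite[Theorems 3.3.1, 3.5.1, 4.3.2]{GHS}. By \eqref{modt}, modulo $t$ we have $\vartheta_p\vartheta_q=\vartheta_{p+q}$ if $p,q$ lie in a common cone, and $\vartheta_p\vartheta_q=0$ otherwise.

\begin{lemma}\label{rules}
Let $k\ge1$. Write \textup{l.o.t.}\ for a universal polynomial expression in the coefficients of $g_y$ and $\vartheta_p(y^+)$ modulo $t^k$.
\begin{enumerate}
\item If $y$ is interior to $\C\sigma$ and $p\in\C\sigma$, then
\[[\vartheta_p(y^-)-\vartheta_p(y^+)]_k=\ell(p)z^p[f_y]_k+\textup{l.o.t.}\]
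\item Let $y\in\C\rho$ with $\rho=\sigma\cap\sigma'$, and let $y^-$ be the side of $\sigma$. If $p\in\C\sigma$, the part of $[\vartheta_p(y^-)]_k$ with $\ell_\rho<0$ consists of \textup{l.o.t.}
\item If instead $p\in\C\sigma'$ and $\ell_\rho(p)=-1$, the part of $[\vartheta_p(y^-)]_k$ with $\ell_\rho=-1$ is $z^p[g_y]_k+\textup{l.o.t.}$
\end{enumerate}
\end{lemma}
\begin{proof}
Expand \eqref{cross} using \eqref{modt}. In (2), both factors on the right are divisible by $t$.
\end{proof}

\begin{lemma}\label{determined}
A consistent diagram is determined by its structure constants.
\end{lemma}
\begin{proof}
Take two diagrams with the same ring $R$ and work modulo $t^N$. A general $x\in\C\sigma$ lies in an open convex cone $U$ that meets no nontrivial wall of either diagram. Let $p\in U$ be integral and far from $\partial U$. A broken line for $p$ cannot cross a facet of $\C\sigma$, and its exponents stay within bounded distance of $p$, hence in $U$. Tracing it back from $x$, we see that it stays in $U$. So $\vartheta_p(x)=z^p$ for both diagrams.

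Choose such points $p$ generating $M_\sigma$. The localization of $R/t^N$ at these $\vartheta_p$ is generated by the $\vartheta_p^{\pm1}$, because modulo $t$ it is $\kk[M_\sigma]$. Therefore all $\vartheta_q(x)$ agree for the two diagrams. They determine the $g_y$ by \eqref{cross}.
\end{proof}

\subsection{Toric degeneration setup}

Let $P_v=\{(m,h)\in\Lambda_v\oplus\mathbb Z: h\ge\varphi_v(m)\}$, and let $\m_v$ be the maximal ideal of $\kk\ps{P_v}$. Put $\ord_\sigma(m,h)=h-\varphi_\sigma(m)$ and $\tilde m=(m,\varphi_v(m))$. Thus $P_v$ is defined by $\ord_\sigma\ge0$ for all $\sigma\ni v$. We identify a monomial $t^kz^m$ on $\sigma$ with $(m,k+\varphi_\sigma(m))$. This absorbs the factors $t^{\kappa_\rho}$ in \eqref{cross}.

The \emph{germ} of a diagram at $v$ consists of the $t$-adic limits $f^v_y=\lim_{\varepsilon\to0^+}f_{v+\varepsilon y}$, for $y$ general in a rational hyperplane of $\Lambda_{v,\mathbb R}$. On slabs we multiply by $z^{-m_v}$ to pass to the chart at $v$.

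\begin{defn}
A diagram is \emph{normalized} if every $f^v_y$ lies in $1+\m_v$ and $\log f^v_y\in\kk\ps{P_v}$ contains no pure power of $t$.
\end{defn}

For trivial gluing data, the initial slab functions are $\sum_{m\in\Delta_\rho\cap\Lambda_\rho}a_{\rho,m}z^m$ with $a_{\rho,m_v}=1$ for all $v\in\rho$. The remaining pairs $(\rho,m)$ are \emph{free}. We call $\BP$ \emph{locally rigid} if some values of the free coefficients give a toric log Calabi--Yau space satisfying \cite[Definition 1.26]{GS1}. This is one of the conditions for being special in \cite{Go}. If $\BP$ is simple, it is locally rigid \cite[Remark 1.29]{GS1}, and there are no free pairs since each $\Delta_\rho$ is an elementary simplex.

The conditions for a locally rigid log structure involve only the restrictions of the slab functions to strata of codimension two. By \cite[Definition 1.26(i)]{GS1}, these restrictions contain no free coefficient. So the algorithm runs over the polynomial ring $\kk[a]$ in the free coefficients. We use the following form of its output \cite[Section 3 and Theorem 5.2]{GS1}, \cite[Appendices A.1 and A.4]{GHS}.

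\begin{theorem}[Gross--Siebert]\label{GS}
If $\BP$ is locally rigid, the algorithm produces a consistent normalized diagram with coefficients in $\kk[a]$, whose slab functions reduce modulo $t$ to the initial ones.
\end{theorem}

Here membership in $P_v$ is part of the definition of walls and slabs in \cite{GS1}, and the condition on logarithms is the normalization step of the algorithm. Substituting elements of $\kk\ps t$ for the $a_{\rho,m}$ gives the consistent normalized diagram $\bar\D(a)$.

\subsection{Resolution setup}

The divisor $K_{\bX}+\bX_0$ is Cartier and numerically trivial. Let $G$ be an effective Cartier divisor containing $Z$ and no stratum. For small $\varepsilon$, the pair $(\bX,\bX_0+\varepsilon G)$ is log canonical by inversion of adjunction \cite{Ka}. (One reduces to varieties by spreading out a log resolution over a smooth $\kk[\varpi]$-algebra.) So the log canonical places of $(\bX,\bX_0)$ are exactly the toroidal valuations, given by the rational points of $\bar B$.

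A \emph{partial resolution} is a normal projective birational model $\Y\to\bX$ whose exceptional divisors are log canonical places, and which has a relatively ample divisor supported on $\Y_0$. It is $\Proj$ of an algebra of valuation ideals, and these are monomial outside $Z$. So over $\bX\setminus Z$ it is the toroidal modification given by a subdivision $\mathscr P$ of $\C\bar{\mathscr P}$.

We call $\Y$ \emph{good} if the cones of $\mathscr P$ are unimodular and the components of $\Y_0$ are $\mathbb Q$-Cartier. Then $(\Y,(\Y_0)_{\mathrm{red}})$ is dlt, because it is snc over $\bX\setminus Z$ and this open set meets every log canonical centre.

\begin{defn}\label{res}
A \emph{resolution} is a composition $\pi:\X\to\Y\to\bX$, where $\Y$ is a good partial resolution and $\X\to\Y$ blows up an ideal cosupported on the non-snc locus. We require $\X$ to be regular. We also require the reduced union $D$ of $\X_0$ and the exceptional divisor to be snc, with connected intersections of components.
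\end{defn}

Every resolution has a $\pi$-ample divisor $\psi$ supported on $D$. We have $K_\X+D\equiv\sum a_iD_i$ with $a_i\ge0$, where $a_i>0$ exactly for the divisors exceptional over $\Y$. So the skeleton of $\X$ in the sense of \cite{GS4} is $(\C\bar B,\mathscr P)$. As its boundary components are $\mathbb Q$-Cartier, $\Y$ is snc along its one-dimensional strata (\cite[Section 1.2]{GS4}, following \cite[Theorem 4.5]{NXY}). Since $\bar B$ is a connected manifold, it follows that $\X$ satisfies \cite[Assumptions 1.1 and 1.2]{GS4}.

\subsection{Intrinsic setup}

We need three facts about the canonical wall structure of a resolution \cite[Sections 1.3 and 3.2, Theorems 5.2 and 6.1]{GS4}, \cite[Corollary 1.14]{GS3}.
\begin{enumerate}
\item[(C1)] The kink along a codimension one cone $\rho'\in\mathscr P$ is the class of the curve $X_{\rho'}$. Wall functions are $\exp(c\,t^\beta z^{-u})$ with $u\ne0$ tangent to the wall, and each $\beta$ occurs on finitely many walls. If $c\ne0$, there is a connected curve of class $\beta$ with one puncture, of contact order $u$. The puncture maps to the stratum of the smallest cone containing the wall.
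\item[(C2)] A divisor $E$ supported on $D$ defines a piecewise linear function, with kinks $E\cdot X_{\rho'}$ in the affine structure of $\X$. For a wall, $E\cdot\beta=dE(u)$. If $N^\beta_{pqr}\neq0$, then $E\cdot\beta=E(p)+E(q)-E(r)$.
\item[(C3)] The wall structure is consistent, with structure constants $\sum_\beta N^\beta_{pqr}t^\beta$.
\end{enumerate}

\section{Constructing resolutions}\label{resolutions}

\begin{lemma}\label{fg}
Let $\Y$ be a partial resolution. Let $\nu_i$ be finitely many log canonical places, including the components of $\Y_0$, and let $c_i\in\mathbb Q$. Then
\[\Proj_\Y\bigoplus_{j\ge0}\{f\in\mathcal O_\Y[\varpi^{-1}]:\nu_i(f)\ge jc_i\text{ for all }i\}\]
is a partial resolution.
\end{lemma}
\begin{proof}
For small $\varepsilon$, the pair $(\Y,(\Y_0)_{\mathrm{red}}-\varepsilon\Y_0)$ is klt and the $\nu_i$ have log discrepancy less than $1$. We use \cite{BCHM}, which holds over $\mathcal S$ by \cite[Theorems A and B]{LM}. There is a $\mathbb Q$-factorial crepant klt model $(W,\Delta)$ over $\Y$ whose exceptional divisors are the exceptional $\nu_i$ \cite[Corollary 1.4.3]{BCHM}. Up to a Veronese subalgebra, our algebra is locally the canonical algebra of the klt pair $(W,\Delta-\delta\sum c_iD_{\nu_i})$ for small $\delta$. So it is finitely generated, and its $\Proj$ is a birational contraction of $W$.
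\end{proof}

\begin{cons}\label{extend}
We dominate a partial resolution $\Y$ by a resolution. Lemma \ref{fg}, with one $c_i$ equal to $1$ and the others $0$, realizes the star subdivision at a ray and makes its divisor $\mathbb Q$-Cartier. A sequence of such steps makes $\mathscr P$ unimodular without changing its unimodular cones \cite{KKMS}. One more step at each ray, which is a small modification, makes the model good. We then resolve by blowups over the non-snc locus \cite{Te}. Finally, we make intersections connected by blowing up the strata that lie in exceptional divisors, in order of increasing dimension. Intersections of the other components are already connected, because a cone of $\mathscr P$ is determined by its rays.

Suppose that $\Y$ is already good over an open set $U\subseteq\bX$, and that a resolution is given there. The first steps change nothing over $U$. We blow up the closure of the given centre before applying \cite{Te}, and in the last step we use only the strata missing $U$. The result extends the given resolution.
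\end{cons}

The central fibre is covered by affine open sets $V(\sigma)$, where $V(\sigma)$ is the toric boundary of the affine toric variety of $\C\sigma$ \cite[Theorem 4.14]{GS2}. For each maximal cell $\sigma'$ there is a section $s_{\sigma'}$ of $A|_{\bX_0}$, defined as follows. On the components containing the point $\bar X_{\sigma'}$, it is the monomial section with a fixed nonzero value at that point. On the other components it is zero.

On $V(\sigma)$, the function $s_{\sigma'}/s_\sigma$ vanishes if $\sigma\cap\sigma'=\varnothing$. Otherwise it is a nonzero multiple of the character $\chi^{\lambda_{\sigma'}}$, where $\lambda_{\sigma'}=\varphi_\sigma-\varphi_{\sigma'}$ in the chart at any common vertex.

Choose $d$ such that $dA$ is globally generated and $H^1(\bX,dA)=0$. Let $\mathcal I_{\sigma'}=(s_{\sigma'}^d,\varpi)\subseteq\mathcal O_{\bX}$. A resolution is \emph{adapted} if, for some such $d$, all the $\mathcal I_{\sigma'}$ become invertible on it.

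\begin{prop}\label{adapted}
For large $d$, the normalized blowup of $\prod\mathcal I_{\sigma'}$ is a partial resolution. Hence adapted resolutions exist, and the generic fibre of any resolution extends to an adapted one.
\end{prop}
\begin{proof}
Let $E$ be an exceptional divisor, with valuation $\nu$ and centre $W$. Let $\bar X_\tau$ be the smallest stratum containing $W$, and choose $\sigma\supseteq\tau$. At the generic point of $W$, lift each $\chi^{\lambda_{\sigma'}}$ to a function $x_{\sigma'}$ on $\bX$. Let $T$ be the set of $\sigma'$ with $d\,\nu(x_{\sigma'})=\nu(\varpi)$. Then $\kk(E)$ is algebraic over the field generated by $\kk(W)$ and the residues $\bar x_{\sigma'}$ of $x_{\sigma'}^d/\varpi$, for $\sigma'\in T$.

If $d$ exceeds the number of maximal cells, $\prod_Tx_{\sigma'}$ is not divisible by $\varpi$. So it is nonzero on some component through $W$. Thus the $\lambda_{\sigma'}$ with $\sigma'\in T$ vanish at a common vertex of $\tau$, and their restrictions to $\C\tau$ span a lattice of rank at most $\dim\tau$.

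A relation $\sum b_{\sigma'}\lambda_{\sigma'}=\sum c_{\sigma'}\lambda_{\sigma'}$ on $\C\tau$, with nonnegative coefficients, gives $\prod x_{\sigma'}^{b_{\sigma'}}\equiv u\prod x_{\sigma'}^{c_{\sigma'}}$ modulo $\varpi$ for a unit $u$. If $d$ exceeds $\sum b_{\sigma'}$ and $\sum c_{\sigma'}$, taking valuations shows that these sums are equal and that $\prod\bar x_{\sigma'}^{\,b_{\sigma'}-c_{\sigma'}}\in\kk(W)$. There are finitely many triples $(\sigma,\tau,T)$, so for large $d$ this applies to a basis of the relations.

Hence $n=\dim E\le\dim W+\dim\tau$, which forces $W=\bar X_\tau$. At the generic point of $\bar X_\tau$ the ideals are monomial in a toroidal chart, so $\nu$ is toroidal. The last statement follows from Construction \ref{extend}.
\end{proof}

\section{Scattering diagram interpretation of the basechange}\label{interp}

\subsection{Basechange of the canonical scattering diagram}

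Fix a resolution, and choose $b$ such that $\mathcal H=b\,\pi^*A+\psi$ is ample. By (C2), the points $p,q,r$ and the number $\pi^*A\cdot\beta$ determine $\mathcal H\cdot\beta$. Only finitely many effective classes have a given $\mathcal H$-degree. So \eqref{ring} defines elements $\alpha_{pqr}\in\kk\ps t$.

\begin{cons}\label{DA}
A linear function $\lambda\in M_\sigma^*$ gives a divisor supported on $D$ that is principal near $\pi^{-1}(\bar X_\sigma)$. It has degree zero on all curves in this fibre. By (C2), the affine structure of $\X$ is therefore the standard one inside $\C\sigma$.

Suppose that a nontrivial wall meets the interior of $\C\sigma$ and has $\pi^*A\cdot\beta=0$. Its curve lies in the same fibre by (C1). So $\lambda(u)=0$ for all $\lambda$, contradicting $u\neq0$. Thus all such walls have $\pi^*A\cdot\beta>0$. Taking $E=\X_0$ in (C2) shows that all wall exponents have degree zero.

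Now substitute $t^\beta\mapsto t^{\pi^*A\cdot\beta}$. The kinks inside $\C\sigma$ become trivial. If $\rho'\in\mathscr P$ has codimension one and lies in $\C\rho$, then $X_{\rho'}\to\bar X_\rho$ is birational, so the kink becomes $\kappa_\rho$. Transport across $\rho'$ has the form $m\mapsto m+\ell_\rho(m)m_{\rho'}$ with $m_{\rho'}\in\Lambda_\rho$. We define $\D_A$ by letting $f_y$ be the product of the substituted wall functions through $y$, multiplied by $z^{m_{\rho'}}$ if $y\in\rho'\subseteq\C\rho$.

By (C2), a term $t^\beta z^m$ of a product of wall functions at $y$ has $\psi\cdot\beta=-d\psi(m)$. Following a broken line, a term $t^\beta z^m$ of $\vartheta_p(x)$ has $\psi\cdot\beta=\psi(p)-d\psi(m)$. So the coefficient of a given $t^kz^m$ in $f_y$ or $\vartheta_p(x)$ involves only classes of bounded $\mathcal H$-degree. It is well defined, and constant on the pieces of a finite rational polyhedral decomposition. The product of wall functions has constant term $1$.

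By (C3), the identities \eqref{modt}--\eqref{mult} hold coefficientwise, with the structure constants \eqref{ring}. A priori, infinitely many exponents $m$ could occur for one $k$.
\end{cons}

\begin{prop}\label{finite}
For each $k$, only finitely many exponents occur in the $[g_y]_k$. Hence $\D_A$ is a consistent diagram.
\end{prop}
\begin{proof}
We show by induction on $k$ that this holds and that, for each $p$, only finitely many exponents occur in the $[\vartheta_p(x)]_k$ as $x$ varies. The case $k=0$ is clear. For $k\geq 1$, Lemma \ref{rules} applies, and its l.o.t.\ involve only finitely many exponents. Below, ``almost all $m$'' excludes a finite set independent of $x$ and $y$.

\textbf{Step 1.} Fix $\sigma$ and a finite set $\Gamma\subset\C\sigma(\mathbb Z)$ containing the vertices. For $p\in\C\sigma$ and $m\in\Lambda_\sigma$, let $\xi_p(x)$ be the coefficient of $t^kz^{p+m}$ in $\vartheta_p(x)$. For $p,q\in\C\sigma$ we have $\vartheta_p\vartheta_q\in\vartheta_{p+q}+tR$. By induction, $\xi_{p+q}=\xi_p+\xi_q$ for almost all $m$. The relations among the elements of $\Gamma$ are finitely generated. So for almost all $m$ there is a linear form $\xi(x):M_\sigma\to\kk$ with $\xi_p(x)=\langle\xi(x),p\rangle$ for $p\in\Gamma$.

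\textbf{Step 2.} For almost all $m$, Lemma \ref{rules}(1) shows that $\xi$ jumps at an interior wall point $y$ by $c_y\ell$, where $c_y$ is the coefficient of $t^kz^m$ in $f_y$. If $c_y\ne0$, then $\ell(m)=0$. So $\langle\xi(x),m\rangle$ is independent of $x$, and $\xi$ is constant on general lines in direction $m$.

By Lemma \ref{rules}(2), for almost all $m$ we have $\xi_p=0$ next to a facet $\rho$ whenever $p\in\Gamma$ and $\ell_\rho(p+m)<0$. Since $\sigma$ is bounded, for almost all $m$ some facet satisfies this inequality for every $p\in\Gamma$. Hence $\langle\xi,m\rangle=0$ everywhere.

Next to any facet $\rho$ with $\ell_\rho(m)<0$, the form $\xi$ now vanishes on $m$ and on the vertices of $\rho$, so it is zero. Every general line in direction $m$ ends on such a facet. Thus $\xi=0$ everywhere, and all $c_y$ vanish. This proves finiteness for the interior $[f_y]_k$, and for $[\vartheta_p(x)]_k$ with $p,x\in\C\sigma$.

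\textbf{Step 3.} Let $x\in\C\sigma$ and $p\notin\C\sigma$, and choose $q$ in the interior of $\C\sigma$. Then $\vartheta_p\vartheta_q\in tR$, which expresses $z^q[\vartheta_p(x)]_k$ through terms of lower order. Finally, Lemma \ref{rules}(3) gives finiteness for $[g_y]_k$ at slab points.
\end{proof}

\begin{prop}\label{normal}
If the resolution is adapted, then $\D_A$ is normalized.
\end{prop}
\begin{proof}
Fix $v$, with divisor $D_v\subseteq\X$. For $\sigma'\ni v$, let $E_{\sigma'}$ be the divisor on $\X$ cut out by $\mathcal I_{\sigma'}$. On the cones of $\mathscr P$ containing $v$, its function is $d(\varphi_v-\varphi_{\sigma'})$.

The line bundle $d\,\pi^*A-E_{\sigma'}$ is generated by a lift of $s^d_{\sigma'}$ together with $\varpi H^0(\bX,dA)$. So it is nef. The latter sections vanish on $D_v$, so the bundle is trivial on $D_v$.

For a codimension one cone $\rho'\ni v$, it follows that $E_{\sigma'}\cdot X_{\rho'}$ is independent of $\sigma'$. By (C2), the functions $\varphi_{\sigma'}-\varphi_{\sigma''}$ have no kink along $\rho'$. They span $\Lambda_v^*\otimes\mathbb Q$ because $A$ is ample. So near $v$ the affine structure of $\X$ is the chart at $v$, that is, $m_{\rho'}=m_v$.

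Let $t^kz^m$ be the monomial of a wall in $\C\sigma$ near $v$, with class $\beta$. Nefness and (C2) give
\[0\le(d\,\pi^*A-E_{\sigma'})\cdot\beta=d\bigl(k+\varphi_\sigma(m)-\varphi_{\sigma'}(m)\bigr)=d\ord_{\sigma'}(t^kz^m).\]
So the monomial lies in $P_v$. By (C1), each $f_y^v$ is the exponential of a sum of such monomials, all with $m\ne0$.
\end{proof}

\subsection{Changing the resolution}

\begin{prop}\label{change}
Let $\X^0,\X^1$ be resolutions whose ideals in Definition \ref{res} can be chosen to agree on the generic fibre. Then they give the same structure constants \eqref{ring}.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $\mathcal E\to\mathcal S$ be the Tate curve whose central fibre is a cycle of three components, numbered $0,1,2$. Let $\mathcal E^i\subset\mathcal E$ be the complement of the two components other than the $i$th. The product $\bX\times_{\mathcal S}\mathcal E$ is a toric degeneration with dual intersection complex $\bar B\times\mathbb R/3\mathbb Z$.

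Put $\X^2=\X^1$. The good model $\Y^i$ under $\X^i$ is given by Lemma \ref{fg} for some points of $\bar B$ and some numbers. Place these data in the slice $\bar B\times\{i\}$, for $i=0,1,2$, and apply Lemma \ref{fg} to the product. The resulting partial resolution equals $\Y^i\times_{\mathcal S}\mathcal E^i$ over $\mathcal E^i$. Construction \ref{extend} gives a resolution $\mathfrak Z$ that equals $\X^i\times_{\mathcal S}\mathcal E^i$ over $\mathcal E^i$.

Polarize the product by $A+LA_{\mathcal E}$, with $A_{\mathcal E}$ ample and $L\geq1$ arbitrary, and work modulo $t^L$. Only curves contracted in $\mathcal E$ then contribute.

\textbf{Step 2.} Let $p^i$ be the copy of $p\in\C\bar B(\mathbb Z)$ over the $i$th slice. By (C2), applied to divisors from $\mathcal E$, the product $\vartheta_{p^i}\vartheta_{q^i}$ involves only points $r^i$ of the same slice. We claim that its structure constants are those of $\X^i$.

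By \cite[Section 3]{GS3}, the invariant counts genus zero punctured maps $f$ whose third point $x_{\mathrm{out}}$ is fixed in the open stratum of $r^i$. This stratum lies over $\mathcal E^i$. The map to $\mathcal E$ is constant and is fixed by the point constraint. Since $\X^i\times_{\mathcal S}\mathcal E^i\to\X^i$ is strict, the moduli spaces are those of $\X^i$. The obstruction theory is given by the cohomology of $f^*\Theta(-x_{\mathrm{out}})$, with $\Theta$ the log tangent bundle. It acquires only the acyclic summand $\mathcal O(-x_{\mathrm{out}})$. This proves the claim.

\textbf{Step 3.} Consider the diagram of $\mathfrak Z$ on the open strip $\C(\bar B\times(0,1))$. The lattices are $M_\sigma\oplus\mathbb Ze$, and $p^1=p^0+\deg(p)e$. The coordinate $s$ dual to $e$ comes from a divisor on $\mathcal E$. By (C2), the exponents of all $g_y$ in the strip satisfy $s=0$.

We claim that the diagram is invariant under translation along $e$. Assume this modulo $t^k$, where $1\le k<L$. Then hyperplanes not containing $e$ have $f_y\equiv1$ modulo $t^k$, and all $\vartheta_p(x)$ are invariant modulo $t^k$.

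Take general points $x$ and $x'=x+ce$ of the strip over a cell $\sigma$. For $p\in\C(\sigma\times[0,1])$, let $\xi_p(x)$ be the coefficient of $t^kz^{p+m}$ in $\vartheta_p(x')-\vartheta_p(x)$. Lemma \ref{rules}(1), applied along the segment from $x$ to $x'$, gives $\xi_p=\langle\xi,p\rangle$ for a linear form $\xi$ with $\langle\xi,m\rangle=0$. It also shows that $\xi=0$ unless $0\ne m\in\Lambda_\sigma$.

For such $m$, move $x$ and $x'$ together in direction $m$. The walls crossed do not contain the exponent $m$, and the l.o.t.\ at the two points agree. So $\xi$ does not change. The points reach a facet $\rho\times[0,1]$ with $\ell_\rho(m)<0$. There $\xi$ vanishes on the facet by Lemma \ref{rules}(2). As it also vanishes on $m$, we get $\xi=0$.

By Lemma \ref{rules}(1), the interior functions are invariant modulo $t^{k+1}$. Hence so are all the $\vartheta_p(x)$, and then so are the $g_y$ at slab points, by Lemma \ref{rules}(3). The claim follows.

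\textbf{Step 4.} Crossing a slice costs at least $t^L$, so broken lines ending in the strip stay in it. If $\gamma$ is a broken line for $p^0$ ending at $x$, then $\gamma+(\deg\gamma-\deg x)e$ is a broken line for $p^1$ ending at $x$, by Step 3. This is a bijection. Indeed, $s$ is constant on the first line and $\deg-s$ is constant on the second, so both stay in the strip. Therefore
\[\vartheta_{p^1}(x)=z^{\deg(p)e}\,\vartheta_{p^0}(x).\]
By \eqref{modt}, the $\vartheta_{r^0}$ are linearly independent as functions on the strip. So the two slices have the same structure constants modulo $t^L$. Step 2 finishes the proof, as $L$ is arbitrary.
\end{proof}

Propositions \ref{adapted}, \ref{normal} and \ref{change}, together with Lemma \ref{determined}, give the following.

\begin{cor}\label{all}
For every resolution, $\D_A$ is a consistent normalized diagram.
\end{cor}

\section{Relating the canonical and algorithmic scattering diagrams}\label{relating}

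\subsection{Consistency near a vertex and along a slab}

Consider a consistent normalized diagram. Let $\tau\ni v$ be a cell of codimension two, and fix a general point $w\in\tau_v$. The walls of the germ that contain $w$ correspond to rays $\mathfrak r$ in the plane $(\Lambda_v/\Lambda_\tau)_{\mathbb R}$, with functions $f_{\mathfrak r}\in1+\m_v$. Crossing $\mathfrak r$ acts on $\kk\ps{P_v}$ by $z^\mu\mapsto f_{\mathfrak r}^{\ell(\mu)}z^\mu$.

Automorphisms like these multiply each monomial by a unit, which we call its \emph{multiplier}. Those whose multipliers are $1$ modulo a given monomial ideal form a normal subgroup.

\begin{lemma}\label{vertex}
\begin{enumerate}
\item For each $N$ there is a conical neighbourhood $U$ of $v$ with the following property. For $m\in\Lambda_v$, all large $j$ and general $x\in U$,
\[\vartheta_{jv+m}(x)\equiv z^{jv}z^{\tilde m}u\pmod{t^N},\qquad u\in1+\m_v,\]
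and $u=1$ if $m=0$.
\item The product $\theta$ of the crossings of all rays $\mathfrak r$, in cyclic order, is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $U$ convex in the chart at $v$, such that on $U$ the diagram agrees with its germ modulo $t^N$. A broken line of order less than $N$ has fewer than $N$ bends and slab crossings. While it stays in cells containing $v$, its exponents are within a bounded distance of $jv$, independently of $j$. For large $j$ it therefore cannot cross a facet missing $v$, and its exponents lie in $U$.

Tracing the line back from $x$, we see that it stays in $U$. The straight line contributes $z^{jv}z^{\tilde m}$, and every bend multiplies by a term in $\m_v$. If $m=0$, no wall is crossed.

(2) Let $I_N$ be generated by the monomials with $\ord_\sigma\ge N$ for some $\sigma\ni v$. By \eqref{cross}, $\theta$ fixes the elements $z^{\tilde m}u$ of (1) modulo $I_N$. Suppose that the multipliers of $\theta$ lie in $1+\m_v^i$, which holds for $i=1$. Then $\theta(u)/u\in1+\m_v^{i+1}$. Taking $N$ large shows that the multiplier of $z^{\tilde m}$ lies in $1+\m_v^{i+1}$. Since $P_v$ is generated by $t$ and the $\tilde m$, induction gives $\theta=\mathrm{id}$.
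\end{proof}

\begin{lemma}\label{slab}
\begin{enumerate}
\item In a consistent diagram, $[f_y]_0$ is independent of $y\in\C\rho$.
\item Let $k\ge1$. Suppose that two consistent diagrams $f,f'$ agree modulo $t^k$ at slab points and modulo $t^{k+1}$ at interior points. Then $[f'_y-f_y]_k$ is independent of $y\in\C\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=\sigma\cap\sigma'$, $\ell=\ell_\rho$ and $\kappa=\kappa_\rho$. Identify $t^jz^m$ on $\sigma$ with $t^{j+\kappa\ell(m)}z^m$ on $\sigma'$. Let $P_\rho$ consist of the monomials whose orders on both sides are nonnegative, and let $I_N$ be generated by those with one order at least $N$. By \eqref{cross}, the $\vartheta_p(y^\pm)$ have exponents in $P_\rho$, and they are related by $z^m\mapsto f_y^{\ell(m)}z^m$.

Fix $N>k+\kappa$ and work modulo $t^N$ on each side. Join two slab points $y,y'$ by a general path in $\C\rho$, and push it slightly to both sides to form a loop.

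\textbf{Step 1.} The interior walls crossed by the loop have exponents in $P_\rho$. To see this, consider the walls in $\C\sigma$ that meet the path at one point. They all meet $\C\rho$ along the same hyperplane. Suppose that one contains a monomial $t^jz^m\notin P_\rho$, with $j$ minimal. Then $\ell(m)\neq0$, so only one of these walls is tangent to $m$. Choose $p\in\C\rho$ on which its normal is nonzero. Crossing all these walls changes the coefficient of $t^jz^{p+m}\notin P_\rho$ in $\vartheta_p$. But this coefficient is zero both before and after, a contradiction. The same argument applies in $\C\sigma'$.

\textbf{Step 2.} Let $\mathcal O$ be the Artinian local ring obtained from $\kk[P_\rho]/I_N$ by inverting the nonzero elements of $\kk[M_\rho]$. The loop gives an automorphism $\theta$ of $\mathcal O$ that fixes $t$ and all $\vartheta_p(y^+)$.

These elements determine $\theta$. Indeed, by \eqref{modt} and \eqref{cross}, the theta functions of a basis of $M_\rho$ lying in $\C\rho$ generate a coefficient field. The maximal ideal is generated by $t$, $\vartheta_p$ and $\vartheta_q$, where $p\in\C\sigma$, $q\in\C\sigma'$ and $\ell(p)=-\ell(q)=1$. So $\theta=\mathrm{id}$, and its multipliers are $1$ modulo $I_{N-\kappa}\subseteq I_{k+1}$. Modulo $I_1$, the multipliers are the powers of $f_y/f_{y'}$. This proves (1).

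\textbf{Step 3.} In (2), take multipliers modulo $I_{k+1}$. The interior crossings of the two diagrams agree. The crossings at $y$ differ by $z^m\mapsto(1+t^kh_y)^{\ell(m)}z^m$, where $h_y=[f_y'-f_y]_k/[f_y]_0$. This automorphism commutes with all the crossings, because $t^kI_1\subseteq I_{k+1}$ and the crossings act trivially on $\mathcal O/I_1$. Both loop products are trivial, so $h_y=h_{y'}$.
\end{proof}

\subsection{Uniqueness}

Fix one slab point $y_\rho\in\C\rho$ for each $\rho$.

\begin{theorem}\label{unique}
A consistent normalized diagram is determined by the coefficients, in $\kk\ps t$, of $z^m$ in $f_{y_\rho}$ for the free pairs $(\rho,m)$.
\end{theorem}
\begin{proof}
We first note that
\begin{equation}\label{polytope}
\bigcap_{v\in\rho}(m_v+\rho_v)\subseteq\Delta_\rho .
\end{equation}
Indeed, a linear function whose minimum on $\rho$ is attained at $v$ is bounded below on the left side by its value at $m_v$.

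Let $f,f'$ be two diagrams with the same free coefficients. By Lemma \ref{slab}(1) and normalization, $[f_y]_0$ has exponents in the left side of \eqref{polytope} and coefficient $1$ at each $m_v$. So the diagrams agree modulo $t$. Suppose that they agree modulo $t^k$, with $k\ge1$.

\textbf{Step 1.} Take $v$, $\tau$ and $w$ as in Lemma \ref{vertex}. Call a monomial $t^jz^m$ on a ray $\mathfrak r$ \emph{outgoing} if $-m$ maps to a nonzero vector of $\mathfrak r$. Suppose that $\mathfrak r$ lies in $\sigma'$. By strict convexity, the monomial is outgoing exactly when $\ord_\sigma\le\ord_{\sigma'}=j$ for all $\sigma\supseteq\tau$, with strict inequality for some $\sigma$.

We claim that no difference $f'_{\mathfrak r}-f_{\mathfrak r}$ contains an outgoing monomial of order $k$. Otherwise choose one, $z^\mu$ on $\mathfrak r$, with $\sum_{\sigma\supseteq\tau}\ord_\sigma\mu$ minimal. Let $J$ be the ideal generated by the $z^{\mu'}$ with $\ord_\sigma\mu'>\ord_\sigma\mu$ for some $\sigma\supseteq\tau$.

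Suppose that $z^{\mu'}\notin J$ occurs in the difference on a ray $\mathfrak r'$. It has order at least $k$ on its own cell, while $\ord_\sigma\mu'\le\ord_\sigma\mu\le k$ for all $\sigma\supseteq\tau$. So it is outgoing of order $k$. By minimality its orders equal those of $\mu$, which gives $\mathfrak r'=\mathfrak r$.

Modulo $J$, the two products in Lemma \ref{vertex}(2) thus differ only in the factor at $\mathfrak r$. Both are the identity, so $f_{\mathfrak r}\equiv f'_{\mathfrak r}$ modulo $J$. This contradicts $z^\mu\notin J$.

\textbf{Step 2.} We show that the interior functions agree modulo $t^{k+1}$. Fix $\sigma$ and $m\in\Lambda_\sigma$, and let $c_y$ be the coefficient of $t^kz^m$ in $f'_y-f_y$. For $m=0$ it vanishes by Definition \ref{diagram}(1), so let $m\ne0$.

The theta functions of the two diagrams agree modulo $t^k$. For $p\in\C\sigma$, let $\xi_p(x)$ be the coefficient of $t^kz^{p+m}$ in their difference. By Lemma \ref{rules}(1), it jumps by $c_y\ell(p)$ at $y$. Fixing a base point $x_0$, we get
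\[\xi_p(x)-\xi_p(x_0)=\langle\xi(x),p\rangle,\]
where $\langle\xi,m\rangle=0$ and $\xi$ is constant on general lines in direction $m$.

Next to a facet $\rho$ with $\ell_\rho(m)<0$, Lemma \ref{rules}(2) gives $\xi_p=0$ for $p\in\C\rho$. So $\xi$ takes a single value $\xi^\rho$ along this facet. It follows that $\xi(x)=\xi^\rho$, where $\rho$ is the facet met by $x+\mathbb R_{\ge0}m$.

If some $c_y$ is nonzero, then $\xi^\rho\ne\xi^{\rho'}$ for two such facets meeting in a cell $\tau$ of codimension two. Then $c_y\ne0$ along the whole wall $(\C\tau-\mathbb R_{\ge0}m)\cap\C\sigma$. At any vertex of $\tau$ this is an outgoing difference of order $k$, contrary to Step 1.

\textbf{Step 3.} By Lemma \ref{slab}(2), $\delta_\rho=[f'_y-f_y]_k$ is independent of $y\in\C\rho$. Apply Step 1 to each facet $\tau$ of $\rho$ and each vertex $v\in\tau$. It shows that the exponents of $\delta_\rho$ lie in $m_v+\rho_v$ for every $v\in\rho$, hence in $\Delta_\rho$ by \eqref{polytope}.

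Both $z^{-m_v}\delta_\rho$ and $z^{-m_v}[f_y]_0$ have exponents in the strictly convex cone $\rho_v$. So the coefficient of $z^{m_v}$ in $\delta_\rho$ is the coefficient of the pure power $t^k$ in $\log f'^{\,v}_y-\log f^v_y$. It vanishes by normalization. The other coefficients of $\delta_\rho$ belong to free pairs, and vanish by hypothesis.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem A]
Resolutions exist by Construction \ref{extend}. By Corollary \ref{all}, $\D_A$ is consistent and normalized, and its ring is \eqref{ring}.

Let $\BP$ be locally rigid. By Theorem \ref{GS}, for a free pair $(\rho,m)$ the coefficient of $z^m$ at $y_\rho$ in $\bar\D(a)$ is $a_{\rho,m}+tG_{\rho,m}(a,t)$, with $G_{\rho,m}\in\kk[a]\ps t$. Solving order by order, there are unique $a_{\rho,m}\in\kk\ps t$ for which these equal the corresponding coefficients of $\D_A$. Then $\D_A=\bar\D(a)$ by Theorem \ref{unique}. In the simple case there is nothing to solve for. Equal diagrams have equal theta functions, and hence equal rings.
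\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{modt}, $\Proj R/t$ is the union of the toric varieties of the cells of $\bar{\mathscr P}$, glued along their strata. The graded pieces of $R$ are finite free modules. So $R$ is finitely generated, and $\check\X_A$ is flat and projective.

Fix $v$, and let $\mathcal A$ be the $t$-adic completion of the degree zero part of $R[\vartheta_v^{-1}]$. The ring $\mathcal A/t\cong\kk[P_v]/t$ has a basis indexed by $m\in\Lambda_v$. The basis element for $m$ lifts to $\vartheta_{jv+m}/\vartheta_{jv}$ for any large $j$.

Evaluate theta functions at $v+\varepsilon x$, for a fixed general $x\in\sigma_v$, and let $\varepsilon\to0$. This gives a homomorphism $\mathcal A\to\kk[\Lambda_\sigma]\ps t$. By Lemma \ref{vertex}(1), it sends $\vartheta_{jv+m}/\vartheta_{jv}$ into $z^{\tilde m}(1+\m_v)$ modulo $t^N$, once $j$ is large. As $N$ is arbitrary, the image has exponents in $P_v$. We obtain a local homomorphism
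\[\widehat{\mathcal O}_v\longrightarrow\kk\ps{P_v}\]
from the completed local ring of $\check\X_A$ at the point corresponding to $v$. It is surjective on cotangent spaces, hence surjective. Modulo $t$ it is a surjective endomorphism of the Noetherian ring $\kk\ps{P_v}/t$, hence an isomorphism. By flatness over $\kk\ps t$ it is an isomorphism. Modulo $t$ it multiplies each monomial by a unit, because ideals of $\kk\ps{P_v}$ are closed.

By Artin approximation \cite{Ar}, $\check\X_A$ is \'etale locally isomorphic to $\Spec\kk[P_v]$ over $\kk\ps t$ near this point. These models recover $\Sigma_v$ and $\varphi_v$. The complement of these neighbourhoods and of the smooth locus contains no stratum, and has relative codimension at least two. The family is Gorenstein because its central fibre is. So the total space and the generic fibre are normal. The generic fibre is connected because $h^0(\mathcal O)=1$ on the central fibre. Thus $\check\X_A$ is a toric degeneration with the stated intersection complex.
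\end{proof}

\begin{proof}[Proof of Corollary C]
An admissible resolution is a logarithmic modification of a strongly admissible one $\X'$. The latter is log smooth and minimal, and has a $\pi$-ample divisor supported on its central fibre \cite[Sections 1, 4.3 and 6.1]{Go}. By the negativity lemma it is crepant over $(\bX,\bX_0)$, so it is a partial resolution. A projective unimodular subdivision turns $\X'$ into a resolution in the sense of Definition \ref{res}.

Under a logarithmic modification, the structure constants change by pushing forward curve classes \cite[Corollary 1.6]{J}. So all these models give the same ring \eqref{ring}, and Theorem A applies. For the degenerations of threefolds in question, $\BP$ is simple and \cite[Theorem C]{Go} provides the admissible resolution.
\end{proof}

\section{Discussion of the results}\label{disc}

\noindent\textbf{Free coefficients.}
When free pairs exist, the initial slab functions alone do not determine a consistent normalized diagram. Replacing a coefficient $a_{\rho,m}$ by $a_{\rho,m}+t$ changes $\bar\D(a)$ but not its reduction modulo $t$. For this reason we prove Theorem \ref{unique} rather than use the uniqueness statement in \cite[Section 3.2]{Go}, which omits this freedom. In that section the mirror is characterized by a consistent diagram extending the initial slab functions, and $\D_A$ is such a diagram. We do not claim that the series $a_{\rho,m}$ in Theorem A(2) are constant.

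\medskip\noindent\textbf{Minimal resolutions and gluing data.}
Our resolutions need not be minimal, so we do not obtain the existence of admissible resolutions predicted in \cite{Go}. The comparison of the two mirrors does not require it. We also work only with trivial gluing data, and do not treat the extension over the Gross--Siebert locus proposed in \cite[Section 6.2]{Go}.

\end{document}
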